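\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\ee}{\varepsilon}
\newcommand{\tO}{\widetilde O}

\title{Levels, Brillouin Zones, and Order-$k$ Voronoi Tessellations\\ in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{$k$-set} of a finite set in $\R^d$ is a subset of $k$ points that a hyperplane separates from the rest. We prove that $n$ points in $\R^3$ have $O(nk^{1+\ee})$ $k$-sets and $O(n^{2+\ee})$ halving planes, for every $\ee>0$. The exponents are best possible, and the previous bounds were $O(nk^{3/2})$ and $O(n^{5/2})$. It follows that the order-$k$ Voronoi tessellation of any $n$ points in $\R^3$ has $O(n^2k^{1+\ee})$ regions, which is again tight up to the $\ee$, and that every $k$-th Brillouin zone of a Delone set in $\R^3$ has $O(k^{2+\ee})$ chambers. The proof combines hierarchical cuttings with an entropy argument for families of affine functions.
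\end{abstract}

\section{Introduction}
\label{sec:1}

Let $a$ be a point of a locally finite set $A\subseteq\R^d$. Its \emph{$k$-th Brillouin zone} is the closure of the set of points that have $a$ as their $k$-th nearest neighbor in $A$. The bisectors between $a$ and the other points cut this zone into convex \emph{chambers}, and the chambers of all $k$-th zones together refine the \emph{order-$k$ Voronoi tessellation} of $A$. In the plane, the size of this tessellation has been known since the work of Lee \cite{Lee82}. In $\R^3$, Clarkson and Shor \cite{CS89} determined the worst-case total size of the first $k$ tessellations, but no tight bound was known for a single one; see \cite{EO20}.

The obstacle is the $k$-set problem, which goes back to Lov\'asz \cite{Lov71} and to Erd\H{o}s, Lov\'asz, Simmons, and Straus \cite{ELSS73}. As observed by Edelsbrunner, Garber, Ghafari, Heiss, Saghafian, and Wintraecken \cite{EGGHSW}, an inversion at $a$ turns the chambers of the $k$-th zone into $(k-1)$-sets. They deduce a bound of $O(k^{5/2})$ chambers for Delone sets in $\R^3$, and they ask whether the exponent can be lowered to $2$ for the integer lattice. Their exponent comes from the bound $O(nk^{3/2})$ of Sharir, Smorodinsky, and Tardos \cite{SST01} on the number of $k$-sets in $\R^3$, the last in a line of results that starts with \cite{BFL90}. T\'oth \cite{Tot01} constructed sets with $nk\,e^{\Omega(\sqrt{\log k})}$ $k$-sets. In the plane, Dey's bound of $O(n^{4/3})$ halving lines \cite{Dey98} was recently lowered by a small, unspecified power of $n$ \cite{OAI26}. We determine the exponent in three dimensions, and we state the result in its dual form.

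\begin{theorem}[Size of a Level]
\label{thm:main}
Let $d\in\{2,3\}$ and $\ee>0$. In a simple arrangement of $n$ non-vertical hyperplanes in $\R^d$, the number of vertices with exactly $k$ hyperplanes below them is $O(n^{d-1+\ee})$, uniformly in $k$.
\end{theorem}

The planar case is the first step of an induction and is used in the proof for $d=3$. The consequences in $\R^3$ are
\begin{itemize}
\item $O(n^{2+\ee})$ halving planes and $O(nk^{1+\ee})$ $k$-sets for $n$ points;
\item $O(n^2k^{1+\ee})$ regions in the order-$k$ Voronoi tessellation of $n$ points;
\item $O(k^{2+\ee})$ chambers in every $k$-th Brillouin zone of a Delone set.
\end{itemize}

Here is the idea. If the theorem fails, then cutting space recursively along an extremal level gives a tree of simplices whose vertical projections shrink faster than their lists of hyperplanes. A typical hyperplane visits many simplices at every scale, and a typical simplex sees many hyperplanes that cross each other. By turning a hyperplane about one place and turning it back about another, we move it without changing its distribution much. The heights of the hyperplanes are therefore evenly spread at all scales, and this requires more hyperplanes than there are.

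Getting invariance from such a commutator is the principle behind the high entropy method of Einsiedler and Katok \cite{EK03}. The comparison of entropies across scales is inspired by work on self-similar and self-affine measures \cite{Hoc14,HR22} and on projections of regular sets \cite{Orp24}, and the passage to a stationary sequence of scales follows Furstenberg \cite{Fur08}. We use none of their theorems. The tree is a variant of Chazelle's hierarchical cuttings \cite{Cha93}. The role of Lov\'asz's lemma is played by Clarkson's bound on local minima \cite{Cla93}, which we extend using the sampling identity of G\"artner and Welzl \cite{GW01}. Like the planar argument in \cite{OAI26}, ours goes by contradiction and provides no explicit constants.

\smallskip\noindent
\emph{Outline.}
Section~\ref{sec:2} collects definitions and tools. Section~\ref{sec:3} proves that certain trees of polytopes have bounded depth. Section~\ref{sec:4} constructs the cuttings, and Section~\ref{sec:5} combines the two to prove Theorem~\ref{thm:main}. Section~\ref{sec:6} derives the bounds on $k$-sets, tessellations, and zones. Section~\ref{sec:7} lists open questions.

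\section{Geometric Background}
\label{sec:2}

This section fixes the notation and recalls the facts we use about samples, affine functions, and entropy. We omit rounding to integers where it has no effect.

\subsection{Levels and Bands}

Write $D=d-1$. We identify a non-vertical hyperplane in $\R^d$ with the affine function $z\colon\R^D\to\R$ whose graph it is, and thus with a point in $\R^{D+1}$. An arrangement is \emph{simple} if any $d$ of its hyperplanes meet in exactly one point and no $d+1$ have a common point. The \emph{level} of a point is the number of hyperplanes strictly below it. For a fixed $k$, the \emph{band of width $w\ge1$} consists of the points whose level differs from $k$ by at most $w$.

Let $\alpha_d$ be the infimum of the $a\ge0$ such that every band of width $w$ in every simple arrangement of $n$ hyperplanes in $\R^d$ contains $O(n^{D+a}w^{1-a})$ vertices. Clearly, $\alpha_1=0$ and $\alpha_d\le1$. We will prove $\alpha_2=\alpha_3=0$, which implies Theorem~\ref{thm:main}.

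\subsection{Random Samples}

A hyperplane \emph{crosses} a simplex if it strictly separates two of its vertices. In a simple arrangement, only $O(1)$ hyperplanes meet a closed simplex without crossing it. The following is a special case of the theorems on nets and relative approximations for set systems of bounded VC-dimension \cite{HS11,HW87}.

\begin{proposition}[Random Samples]
\label{prop:sample}
Given at most $M$ hyperplanes in dimension at most $3$, pick each independently with probability $ms/M\le1$, in which $s\ge2$ and $m$ exceeds a sufficiently large constant times $\log s$. With probability $1-e^{-\Omega(m)}$, the following holds for every set $X$ that consists of the hyperplanes crossing a simplex, or of the hyperplanes below one point and above another: $X$ contains $O(m+ms|X|/M)$ picked hyperplanes, and it contains at least one if $|X|\ge M/s$.
\end{proposition}

We also need the Zone Theorem \cite{ESS93}: in an arrangement of $n$ hyperplanes in $\R^d$, the cells that meet a further hyperplane have $O(n^{d-1})$ faces in total. The notation $\tO$ hides powers of the logarithm of the sampling parameter.

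\subsection{Affine Functions}

Every compact set of vectors in $\R^{D+1}$ contains a \emph{spanner}: at most $D+1$ independent members such that every member is their combination with coefficients in $[-1,1]$. Indeed, by Cramer's rule, a basis of the span with maximum determinant will do. This is the classic construction of an Auerbach basis.

A \emph{facet function} of a full-dimensional polytope $C\subseteq\R^D$ is an affine function that vanishes on a facet and is positive in the interior. Suppose $C$ has at most $\beta$ facets, with functions $\lambda_a$. By Farkas' lemma, an affine function $f$ that is positive on $C$ can be written as $f=\sum c_a\lambda_a$ with $c_a\ge0$. We fix such a representation and call the hyperplanes $c_a\lambda_a=c_b\lambda_b$ the \emph{kinks} of $f$. On a convex subset of $C$ that misses the kinks, one term is the largest throughout, so
\begin{equation}
\label{eq:dominant}
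0<c_a\lambda_a\le f\le\beta c_a\lambda_a
\end{equation}
for a single $a$. We say that $\lambda_a$ \emph{dominates} $f$ on this subset. Here and later, an equation that holds everywhere or nowhere does not count as a hyperplane.

The next lemma says that few measurements suffice to follow an affine function along a sequence of points, however much its values vary in magnitude. Set $\eta=1/(40(D+1))$.

\begin{lemma}[Prediction]
\label{lem:predict}
Let $\psi$ be affine and non-zero at $x_1,\dots,x_N\in\R^D$. There is a \emph{code}, consisting of $O(1)$ indices and $O(1)$ further bits, that names at most $D+1$ \emph{measured} indices and has the following property. For every $s$, the value $\psi(x_s)$ can be computed with relative error at most $1/10$ from the code, the $N$ points, and approximations with relative error at most $\eta$ of the values at the measured indices that are at most $s$.
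\end{lemma}

\begin{proof}
Let $e_s=(1,x_s)/\psi(x_s)$, let the $e_{k_a}$ form a spanner, and write $e_s=\sum_a\mu_{sa}e_{k_a}$ with $|\mu_{sa}|\le1$. Then $(1,x_s)=\sum_ac_{sa}(1,x_{k_a})$, in which $c_{sa}\psi(x_{k_a})=\mu_{sa}\psi(x_s)$. The $c_{sa}$ are determined by the points and the $k_a$. Let $s_a$ be the first $s$ with $|\mu_{sa}|\ge\eta$. The code lists the $k_a$, the measured indices $s_a$, and the $\mu_{s_aa}$ with relative error at most $\eta$. The measurement at $s_a$ yields $\psi(x_{k_a})$ with relative error at most $3\eta$. In $\psi(x_s)=\sum_ac_{sa}\psi(x_{k_a})$, use these estimates for the terms with $s_a\le s$ and drop the others. Each term causes an error of at most $3\eta|\psi(x_s)|$.
\end{proof}

\subsection{Entropy}

We write $H$ for Shannon entropy and $I$ for mutual information, with natural logarithms. Besides the chain rule, we use two standard facts about the Kullback--Leibler divergence, $\Delta$, of a distribution $\mu$ from another, $\nu$; see \cite{CT06}. The total variation distance is at most $\sqrt{\Delta/2}$, which is Pinsker's inequality, and every event $X$ satisfies
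\begin{equation}
\label{eq:KL}
\mu(X)\log(1/\nu(X))\le\Delta+\log2 .
\end{equation}

\section{Trees of Polytopes}
\label{sec:3}

This section contains the entropy argument. It does not refer to levels, and it holds for every $D\ge1$.

\subsection{Systems}

Fix positive constants $\beta,c,\vartheta,\kappa$ and a function $\zeta(g)$ that tends to $0$ as $g\to\infty$. Implicit constants in this section depend only on these data and on $D$, unless we say otherwise. An \emph{interval of length $g$} is a set $[t,t+g]\subseteq[0,T]$ in which $t$ is a multiple of $g$.

\begin{definition}[System]
\label{def:system}
Consider a rooted tree of depth $T$ whose nodes are full-dimensional convex polytopes in $\R^D$. Each node is contained in its parent and has at most $\beta$ facets and at most $\beta$ children. Let $P_0$ be a distribution of pairs consisting of an affine function, $Z$, and a path, $C_0\supseteq\dots\supseteq C_T$. Each interval $[t,t+g]$ is declared \emph{regular} or not, depending on $Z$ and $C_{t+g}$. Together with an event $E$ with $P_0(E)\ge c$, this is a \emph{system} if the following conditions hold.
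\begin{itemize}
\item[\rm(S1)] On $E$, at most $\zeta(g)T/g$ intervals of length $g$ are irregular, for every $g$.
\item[\rm(S2)] Given $Z$ and $C_t$, and given any hyperplane in $\R^D$, the probability that $[t,t+g]$ is regular and $C_{t+g}$ meets the hyperplane is at most $e^{-\vartheta g}$.
\item[\rm(S3)] Let $[t,t+g]$ be regular, and let $\lambda$ be a facet function of some $C_s$, with $t-g^2\le s\le t$, that is positive on $C_t$. Then for every affine $\psi$, the oscillation of $\psi/\lambda$ on $C_{t+g}$ is at most $e^{-\kappa g}\max_{C_t}|\psi/\lambda|$.
\item[\rm(S4)] $E$ is partitioned into \emph{clusters}. The pairs in a cluster have the same path, any two of their functions agree somewhere in $C_T$, and no function has probability more than $e^{-cT}$ given the cluster.
\item[\rm(S5)] $Z$ takes its values in a set $\Acal$ of at most $e^{(\kappa-\vartheta)T}$ functions.
\end{itemize}
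\end{definition}

Siblings in the tree may overlap, and knowing a node includes knowing its ancestors.

\begin{theorem}[Bounded Depth]
\label{thm:depth}
There is no system whose depth is sufficiently large in terms of $D,\beta,c,\vartheta,\kappa,\zeta$.
\end{theorem}

For the rest of the section, we assume a system of very large depth and show that $H(Z)>(\kappa-\vartheta)T$. We work with distributions $P$ obtained by conditioning $P_0$ on a subset of $E$ whose probability is at least a fixed power of $1/T$. We call them \emph{restrictions}. A statement that depends on an index, such as an interval, \emph{holds with error $\delta$} if its probability of failure, averaged over the index, is $O(\delta)$. A statement that refers to a depth beyond $T$ counts as failed.

\subsection{Avoiding Hyperplanes}

Condition (S2) survives restrictions and small amounts of side information.

\begin{lemma}[Avoidance]
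\label{lem:avoid}
Under a restriction, let $S_0,\dots,S_T$ be random variables with joint entropy at most $3T/g$. For each $i$, let $\Hcal_i$ be a set of at most $e^{\vartheta g/4}$ hyperplanes determined by $Z,C_i,S_0,\dots,S_i$. Then the following statement about an interval of length $g$ holds with error $\zeta(g)+1/g+g/T+o(1)$, as $T\to\infty$: for every $i$ in the interval, $C_{i+2g}$ misses all hyperplanes in $\Hcal_i$.
\end{lemma}

\begin{proof}
We may assume that $g$ is large. For a multiple $t$ of $g$, let $X_t$ be the event that $[t,t+g]$ is regular and $C_{t+g}$ meets a hyperplane in some $\Hcal_i$ with $t-g\le i\le t$. Fix $Z,C_t,S_0,\dots,S_t$. By (S2), $X_t$ has probability at most $e^{-\vartheta g/2}$ if $C_{t+g}$ is drawn from $P_0(\cdot\mid Z,C_t)$. Consider the divergence of the actual conditional distribution of $C_{t+g}$ from this one. By the chain rule, the expected divergences add up to at most $3T/g+o(T)$. Now \eqref{eq:KL} gives $\sum_tP(X_t)=O(T/g^2)+o(T/g)$. It remains to apply (S1) and to note that $C_{i+2g}\subseteq C_{t+g}$.
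\end{proof}

All objects in the lemma may also depend on random choices that are independent of $Z$ and the path, since we can condition on those.

\subsection{Boxes}

Divide $[0,T]$ into $B$ \emph{windows} of length $G=T/B$, and group the windows into \emph{epochs} of $l$ windows each. A partition of a subset of $\Acal\subseteq\R^{D+1}$ is \emph{convex} if its parts have disjoint convex hulls. We will assign a convex partition of $\Acal$ to each node at depth $bG$, for $0\le b\le B$, which refines the partitions assigned to its ancestors. The part of $Z$ in the partition assigned to $C_{bG}$ is the \emph{box} $Q_b$. The boxes are nested and determined by $Z$ and the path, so
\begin{equation}
\label{eq:budget}
\sum_b\log\frac{|Q_b|}{|Q_{b+1}|}\le\kappa T,
\qquad
\sum_bH(Q_{b+1}\mid Q_b,C_{(b+1)G})\le H(Z)\le(\kappa-\vartheta)T .
\end{equation}
For the epoch from $bG$ to $(b+l)G$, we write $\Sigma=(C_{bG},Q_b)$ for its start and $\Xi=C_{(b+l)G}$ for its end. Given $\Lambda\ge1$, a \emph{probe} for the epoch is the sign vector, $V$, of $Z$ with respect to at most $e^{\Lambda G}$ hyperplanes in $\R^{D+1}$ that are determined by $\Sigma$.

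A point of $\R^D$ is \emph{generic} if the functions in $\Acal$ have distinct values there, and we fix a generic point $x(C)$ in every node $C$. Finally, $Z'$ denotes the \emph{partner} of $Z$, a conditionally independent copy given the cluster.

\begin{lemma}[Good Boxes]
\label{lem:boxes}
Let $l,\Lambda,\ee$ be given, let $B$ be large in terms of them, and let $T$ be large in terms of $B$. There are a restriction, a subdivision of the clusters, and boxes such that:
\begin{itemize}
\item[\rm(i)] the boxes are constant on each cluster, and no function has probability more than $e^{-cT/2}$ given its cluster;
\item[\rm(ii)] for every $b$ and every generic $x$ determined by $(C_{bG},Q_b)$, with probability at least $1-\ee$, at least $e^{-G}|Q_b|$ functions in $Q_b$ have their value at $x$ strictly between $Z(x)$ and $Z'(x)$;
\item[\rm(iii)] for every choice of probes, the sum of $I(\Xi;V\mid\Sigma)$ over the epochs is at most $\ee T$.
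\end{itemize}
\end{lemma}

\begin{proof}
We start with $P_0(\cdot\mid E)$ and trivial partitions, and we repair violations one at a time. The count below shows that (i) holds throughout, so all boxes have size at least $e^{cT/2}$.

Suppose (ii) fails for $b$ and $x$. Sort each box at depth $bG$ by the values at $x$, and cut it into consecutive groups that hold between $2e^{-G}$ and $4e^{-G}$ of it. With probability at least $\ee$, $Z$ and $Z'$ lie in equal or adjacent groups. By Cauchy--Schwarz, they lie in the same group with probability at least $\ee/3$. Hence, with probability at least $\ee/6$, the group of $Z$ has probability at least $\ee/6$ given the cluster. Restrict to this event, and refine the clusters and the boxes $Q_b,\dots,Q_B$ by the groups. The probabilities in (i) grow by a factor at most $6/\ee$. Since $|Q_b|$ shrinks by a factor $e^G/4$, there are $O(B^2)$ repairs of this kind.

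Suppose (iii) fails. For each epoch, take the logarithm of the largest number of values of $\Xi$ that are compatible with one value of $\Sigma$, and let $\Phi\le T\log\beta$ be the sum over the epochs. No repair increases $\Phi$. The sum of $-\log P(\Xi\mid\Sigma,V)$ over the epochs is non-negative and has mean at most $\Phi-\ee T$, so it is at most $\Phi-\ee T/2$ with probability $\Omega(\ee)$. Restrict to this event, and further to the most likely values of the integer parts of the terms. What is left has probability $\pi\ge T^{-B-1}$. Refine the boxes by each probe, from the start of its epoch onward. This lowers $\Phi$ by at least $\ee T/2-B$, so there are $O(1/\ee)$ repairs of this kind.

Within a cluster, all probes are defined by the same at most $Be^{\Lambda G}$ hyperplanes. They cut the cluster into at most $e^{(D+2)\Lambda G}$ pieces, which are the new clusters. Discard those whose probability given the old cluster, before restricting, is less than $\frac\pi2e^{-(D+2)\Lambda G}$. This keeps half of what was left, and the probabilities in (i) grow by a factor at most $e^{(D+3)\Lambda G}$. If $B$ is large, all repairs together multiply them by less than $e^{cT/2}$.
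\end{proof}

From now on, $P$ is the restriction provided by this lemma.

\subsection{Rounding}

The ranks of the values $z(x)$ say nothing about their distances, which may for example grow geometrically. The next two lemmas show that $Z$ can nevertheless be rounded, at a cost of $O(G)$ bits per window, with an error that is small compared to
\[
\psi=Z'-Z .
\]
In both lemmas, $\ee$ is assumed to be sufficiently small, and $B$ and $T$ sufficiently large.

\begin{lemma}[Narrow Parts]
\label{lem:narrow}
For all $\delta$ and $A_0$, there are $A_1$ and $A$, independent of $l,\Lambda,\ee,B$, with the following property. Let $R_b\subseteq\Acal$ be a non-empty set of size at most $e^{A_0G}$ determined by $(C_{bG},Q_b)$. Then the same data determine a convex partition of $Q_b$ into at most $e^{AG}$ parts such that, with error $\delta$, the part $U_b$ of $Z$ satisfies
\begin{equation}
\label{eq:narrow}
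|z(x)-z'(x)|\le\eta\,|z(x)-z^\circ(x)|
\quad\text{for all }z,z'\in U_b\text{ and }z^\circ\in R_b,
\end{equation}
at the point $x=x(C_{(b+A_1)G})$.
\end{lemma}

\begin{proof}
Let $A_1$ be a large multiple of $4$ and $g=A_1G/4$. Call $Z$ \emph{clean} if, for every $z^\circ\in R_b$, the function $|Z-z^\circ|$ is positive on $C_{bG+2g}$ and its kinks miss $C_{bG+4g}$. By Lemma~\ref{lem:boxes}(i), the probability of $Z\in R_b$ is negligible. Lemma~\ref{lem:avoid} thus implies that $Z$ is clean with error $\delta$.

The \emph{type} of a clean $Z$ consists of the $z^\circ\in R_b$ whose value at $x$ is closest to $Z(x)$, together with a facet function that dominates $|Z-z^\circ|$ on $C_{bG+4g}$. Two clean members of a cluster agree somewhere in $C_T$, so they lie on the same side of every function in $R_b$. A cluster therefore has at most $2\beta$ types, and with error $\delta$, the type of $Z$ has probability at least $\delta$ given the cluster.

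By Lemma~\ref{lem:boxes}(ii) and $\ee\le\delta^2$, with error $\delta$ there is a member $z$ of this type such that at least $e^{-G}|Q_{b+A_1}|$ values lie between $z(x)$ and $Z(x)$. By \eqref{eq:budget}, this number is at least $e^{-A_2G}|Q_b|$, again with error $\delta$, in which $A_2=1+\kappa A_1/\delta$. The ratio $(z-z^\circ)/(Z-z^\circ)$ equals $1$ at some point of $C_T$. By \eqref{eq:dominant}, it lies in $[\beta^{-2},\beta^2]$ on all of $C_{bG+4g}$.

Select every $\lfloor e^{-A_2G}|Q_b|\rfloor$-th value of $Q_b$ at $x$. One of the selected values, $y$, lies between $z(x)$ and $Z(x)$, so $(y-z^\circ(x))/(Z(x)-z^\circ(x))$ belongs to $[\beta^{-2},\beta^2]$ as well. The thresholds
\[
z^\circ(x)+\frac{j\eta}{2\beta^2}\,\bigl(y-z^\circ(x)\bigr),\qquad 0\le j\le 2\beta^4/\eta+1,
\]
thus enclose $Z(x)$ in an interval of length at most $\frac\eta2|Z(x)-z^\circ(x)|$. Cut $Q_b$ along these thresholds, for all $z^\circ$, all selected values, and the points $x$ of all descendants of $C_{bG}$ at depth $(b+A_1)G$. These are $e^{O(A_0+A_1+A_2)G}$ hyperplanes in $\R^{D+1}$, and the part of $Z$ satisfies \eqref{eq:narrow}.
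\end{proof}

Let $L$ be a constant that divides $G$, and call the intervals of length $L$ \emph{stages}. We fix a representative in each part and write $\tilde Z_b\in U_b$ for the one in the part of $Z$.

\begin{lemma}[Rounding]
\label{lem:round}
For all $\delta$ and $L$, there are $A$ and $L'\ge L$, and for every $l$ there is a $\Lambda$, with the following property. There are convex partitions of the boxes into at most $e^{AG}$ parts, probes, and a rule that guesses $U_b$ from $(\Sigma,V,C_{bG})$. Consider a stage that starts at $i\in[bG,(b+1)G)$, and draw a node $W$ at depth $i+L'$ from $P(\cdot\mid\Sigma,C_i)$, independently of everything else. Then, with error $\delta$, the guess is correct and
\begin{equation}
\label{eq:round}
|Z(x)-\tilde Z_b(x)|\le\eta\,|\psi(x)|\ne0\qquad\text{at }x=x(W).
\end{equation}
\end{lemma}

\begin{proof}
We first choose $R_b$. Let $A_3=2+\kappa/\delta$. For each descendant $C$ of $C_{bG}$ at depth at most $(b+2)G$, cut $Q_b$ into consecutive groups of size about $e^{-A_3G}|Q_b|$ according to the values at $x(C)$. The common refinement has at most $e^{A_0G}$ classes, with $A_0=O(A_3)$, and $R_b$ contains one function from each class. Lemma~\ref{lem:narrow} provides the parts $U_b$.

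Next we choose the probes. By \eqref{eq:budget}, the average of $H(U_b\mid\Sigma,C_{bG})$ is at most $(\kappa l+A)G$. For each node at which a window of the epoch starts, list the parts whose probability, given $\Sigma$ and the node, is at least $e^{-(\kappa l+A)G/\delta}$. Then $U_b$ is listed with error $\delta$. The probe uses a separating hyperplane for any two parts on the same list, which fixes $\Lambda$. It identifies $U_b$ whenever $U_b$ is listed.

Draw $u=\lceil1/\delta\rceil$ further members, $Z^1,\dots,Z^u$, independently from the cluster of $Z$, and let $z^s\in R_b$ be in the class of $Z^s$. Apply Lemma~\ref{lem:boxes}(ii) with index $b+1$, and use \eqref{eq:budget}. With error $\delta$, any two of the $u+2$ members are separated at $x$ by more values than a group holds. By symmetry, $Z(x)$ and $Z'(x)$ are adjacent among the $u+2$ values with probability $O(\delta)$. So with error $\delta$, some $Z^s(x)$, and hence $z^s(x)$, lies strictly between them:
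\begin{equation}
\label{eq:between}
0<|Z(x)-z^s(x)|\le|\psi(x)| .
\end{equation}

Let $(Z^*,C^*)$ be a conditionally independent copy of $Z$ and its path, given $(\Sigma,V,C_i)$. By Lemma~\ref{lem:boxes}(iii), the average of $I(C_{i+L'};V\mid\Sigma,C_i)$ is $O(L'\ee)$, if we ignore the few stages with $i+L'$ beyond the epoch. By Pinsker's inequality, we can couple so that $C^*_{i+L'}=W$ with error $\delta$. If both guesses are correct, then $Z^*\in U_b$. Applying Lemma~\ref{lem:narrow} to the copy, we get with error $\delta$ a point of $W$ at which
\begin{equation}
\label{eq:transfer}
|Z-\tilde Z_b|\le\eta\,|Z-z^s|\qquad\text{for }1\le s\le u .
\end{equation}
The $2u$ hyperplanes $Z-\tilde Z_b=\pm\eta(Z-z^s)$ are independent of $W$, given $(\Sigma,C_i)$. Apply Lemma~\ref{lem:avoid}, with $g=L'/2$ a large multiple of $L$, to the $2u$ hyperplanes that $C_{i+L'}$ is most likely to meet given $(\Sigma,C_i)$. It shows that $W$ misses ours with error $\delta$. Then \eqref{eq:transfer} holds on all of $W$, and together with \eqref{eq:between} it gives \eqref{eq:round}.
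\end{proof}

\subsection{Marks}
\label{sec:marks}

We now fix the constants. Choose an integer $m\ge5+16\kappa/\vartheta$, then a small $\delta_0>0$, and then a large $g$. Set
\[
L=mg,\quad
K=\frac{e^{\kappa(L-4g)}}{(D+1)\beta},\quad
u=\Bigl\lceil\frac1{\delta_0}\Bigr\rceil,\quad
p=\frac{\delta_0}{u\beta^L},\quad
\ee_0=\frac{p}{LK^2}.
\]
After that, we choose $\delta$, which gives $A$ and $L'$, and then $l,\Lambda,\ee,B,T$, in this order.

For each value of $\Sigma$ and each node $v$ at the end of a stage, draw a descendant $L'-L$ steps below $v$ from $P(\cdot\mid\Sigma,v)$, and let $x_v\in v$ be its generic point. These choices are made in advance, and we condition on them throughout. Let $V'$ be the value of the probe at $Z'$.

Consider a stage $[i,i+L]$ in window $b$. A descendant $v$ of $C_i$ at depth $i+L$ is \emph{likely} if $P(v\mid\Sigma,C_i)\ge p$. The \emph{rounded value} $Z[v]$ is the value at $x_v$ of the representative of the part guessed from $V$, and $Z'[v]$ is defined in the same way from $V'$. The stage is \emph{accurate} if both guesses are correct and \eqref{eq:round} holds for $Z$ and for $Z'$ at $x_v$, for every likely $v$. By Lemma~\ref{lem:round}, a stage is accurate with error $\delta/p$.

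In each epoch, list the points $x_v$ for the likely nodes of the accurate stages, in the order of the stages, and apply Lemma~\ref{lem:predict} to $\psi$. We specify an index by its stage and by the position of $v$ among the descendants of $C_i$. The \emph{measurements} are the differences $Z'[v]-Z[v]$ at the measured indices. Their relative error is up to $2\eta$ rather than $\eta$. This replaces $3\eta$ by $4\eta$ in the proof of Lemma~\ref{lem:predict}, and the conclusion stands because $4\eta(D+1)=1/10$.

Let $\Theta$ record which stages of the epoch are accurate, the code, and for each measured index the numbers of the parts of $Z$ and $Z'$ within their common box. Summed over the epochs, the first item has entropy $o(1)T$ as $\delta\to0$, the second has entropy $o(T)$, and the third has entropy at most $2(D+1)AT/l$. Since $A$ does not depend on $l$, we can arrange that
\begin{equation}
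\label{eq:small}
\sum_{\text{epochs}}\bigl[H(\Theta)+I(\Xi;V\mid\Sigma)+(D+1)AG\bigr]\le\ee_0T .
\end{equation}

Number the stages of an epoch $j=0,1,\dots$. We define the \emph{past}, $\Fcal_j$, by induction. It consists of $\Sigma$, $\Theta$, the measurements that belong to the stages $0,\dots,j$, and the variables $Y_0,\dots,Y_{j-1}$ introduced below. If stage $j$ is accurate and $v$ is likely, let $t_v>0$ be the largest number with
\[
P\bigl(|\psi(x_v)|\ge t_v\mid\Fcal_j\bigr)\ge p .
\]
Let $\hat\psi$ be the prediction of $\psi(x_v)$. The \emph{mark} of $v$ is $+$ if $\hat\psi\ge0.9t_v$, it is $-$ if $\hat\psi\le-0.9t_v$, and it is $0$ if $|\hat\psi|\le1.1t_v/K$. In all other cases, $v$ has the empty mark. Observe that
\begin{equation}
\label{eq:marks}
\text{mark }\pm\ \Rightarrow\ \pm(Z'[v]-Z[v])\ge t_v/2,
\qquad
\text{mark }0\ \Rightarrow\ |Z'[v]-Z[v]|\le2t_v/K .
\end{equation}
Conversely, $|\psi(x_v)|\le t_v/K$ forces the mark $0$, and $|\psi(x_v)|\ge t_v$ forces $+$ or $-$. In particular, one of these two signs has probability at least $p/2$ given $\Fcal_j$.

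For each value of $\Fcal_j$, let $v^*$ be a node whose mark has the largest sum of conditional mutual informations with $V$ and with $V'$. The variable $Y_j$ consists of the mark of $v^*$, the node $C_{i+L}$, and the mark of that node. Let $I_j$ be the sum of $I(Y_j;V)$ and $I(Y_j;V')$, computed for the conditional distribution given the value of $\Fcal_j$.

\begin{lemma}[Independence of Marks]
\label{lem:indep}
In every epoch,
\begin{equation}
\label{eq:Ylower}
\sum_jH(Y_j\mid\Fcal_j,V)\ge H(\Xi\mid\Sigma,\Theta)-H(\Theta)-I(\Xi;V\mid\Sigma).
\end{equation}
Furthermore, the average of $\EE I_j$ over all stages is at most $2p/K^2$.
\end{lemma}

\begin{proof}
A measurement belongs to an accurate stage, so the box is determined by $V$ and the node at which this stage starts. The measurement is then determined by $\Theta$. Given $(\Sigma,\Theta,V)$, the past $\Fcal_j$ thus holds no information beyond $Y_0,\dots,Y_{j-1}$. Since the $Y_j$ determine $\Xi$, the left side of \eqref{eq:Ylower} is at least $H(\Xi\mid\Sigma,\Theta,V)$, and \eqref{eq:Ylower} follows.

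On the other hand, $Y_j$ is a function of $\Fcal_j$ and $\Xi$, by Lemma~\ref{lem:predict}. Hence,
\[
\sum_jH(Y_j\mid\Fcal_j)=\sum_jI(Y_j;\Xi\mid\Fcal_j)\le H(\Xi\mid\Sigma,\Theta).
\]
Subtracting \eqref{eq:Ylower} and using \eqref{eq:small}, we see that the $I(Y_j;V\mid\Fcal_j)$ add up to at most $\ee_0T$ over all $T/L$ stages. The same holds for $V'$.
\end{proof}

The next lemma is where (S3) enters.

\begin{lemma}[Small Differences]
\label{lem:smalldiff}
With error $\delta_0$, the node $v=C_{i+L}$ has the mark $0$, and for this $v$, the mark $0$ has probability at least $p$ given $\Fcal_j$.
\end{lemma}

\begin{proof}
With error $\delta_0$, the stage is accurate and $v$ is likely. Draw $u$ conditionally independent copies, $\psi_1,\dots,\psi_u$, of $\psi$ given $\Fcal_j$. By symmetry, $\psi$ is not needed in a spanner of the $u+1$ functions, with error $\delta_0$. In this case, $|\psi|\le(D+1)f$ everywhere, in which $f=\max_s|\psi_s|$.

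The past is determined by $Z$, $C_i$, $\Theta$, and two marks for each earlier stage. Over all epochs, the last two items have entropy at most $3T/g$, so Lemma~\ref{lem:avoid} applies. With error $\delta_0$, the node $C_{i+2g}$ misses the hyperplanes $\psi_s=0$ and $\psi_s=\pm\psi_{s'}$, so $f$ is affine and positive on it. With the same error, $C_{i+4g}$ misses the kinks of $f$. Then a suitably scaled facet function of $C_{i+2g}$ satisfies $0<\lambda\le f\le\beta\lambda$ on $C_{i+4g}$, and there we have $|\psi/\lambda|\le(D+1)\beta$.

With error $\delta_0$, the remaining $m-4$ intervals of length $g$ in the stage are regular. Since $\psi$ vanishes somewhere in $C_T$, the maximum of $|\psi/\lambda|$ on any node of the path below $C_{i+4g}$ is at most its oscillation. Applying (S3) $m-4$ times gives
\[
|\psi(x_v)|\le\lambda(x_v)/K\le f(x_v)/K .
\]
The probability that $|\psi_s(x_{v'})|>t_{v'}$ for some $s$ and some likely $v'$ is at most $u\beta^Lp=\delta_0$. So with error $\delta_0$, we have $|\psi(x_v)|\le t_v/K$, and the mark is $0$. Finally, the probability that some node receives the mark $0$ although this has conditional probability less than $p$ is at most $\beta^Lp\le\delta_0$.
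\end{proof}

\subsection{Counting the Functions}

We can now show that every stage adds about $\log K$ to the entropy of $Z$.

\begin{proof}[Proof of Theorem~\ref{thm:depth}]
Fix an epoch. Call a stage $s$ \emph{active} if its last node, $v$, has the mark $0$, and in this case set $y_s=Z[v]/t_v$. This number differs by at most $1$ from the value of the linear functional $z\mapsto z(x_v)/t_v$ at $Z$. Among the functionals of the active stages $s<j$, choose a spanner, and let $\Pi_j$ be the vector of the integers $\lfloor y_s+\xi_s\rfloor$ for the stages in it. Here the $\xi_s$ are independent and uniform in $[0,1)$, and all entropies are conditioned on them. Set $J_j=\lfloor4y_j\rfloor$ if stage $j$ is active, and $J_j=0$ otherwise.

Given $\Fcal_j$, the vector $\Pi_j$ is a function of $V$, and we write $\Pi_j'$ for the same function of $V'$. By \eqref{eq:marks}, the probability over the $\xi_s$ that $\Pi_j\ne\Pi_j'$ is at most $2(D+1)/K$, whatever the other variables are.

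We first show that the rounded values are spread out. Fix the value of $\Fcal_j$ and a node $v$ whose mark is $0$ with probability at least $p$. Assume that its mark is $+$ with probability at least $p/2$; the other case is symmetric. Define
\[
F_\pi(y)=P(\Pi_j=\pi,\ Z[v]<y\mid\Fcal_j),\qquad
F'_\pi(y)=P(\Pi'_j=\pi,\ Z'[v]<y\mid\Fcal_j).
\]
By the choice of $v^*$ and Pinsker's inequality, conditioning on either of the two marks changes the distributions of $V$ and of $V'$ by at most $\sqrt{I_j/p}$. Using \eqref{eq:marks} first for the mark $0$ and then for the mark $+$, we get
\[
F_\pi(y+t_v/4)\le F'_\pi(y+t_v/2)+e_\pi\le F_\pi(y)+2e_\pi
\]
for all $y$. The errors $e_\pi$ account for the changes of distribution and for the event $\Pi_j\ne\Pi_j'$. They do not depend on $y$, and on average over the $\xi_s$, their sum is $O(1/K+\sqrt{I_j/p})$.

For an active stage, let $q_j$ be the probability, given $\Fcal_j$ and $\Pi_j$, that $\lfloor4Z[v]/t_v\rfloor$ takes its observed value, in which $v=C_{i+L}$ is treated as a fixed node. For the other stages, set $q_j=1$. Let $X_j$ be the event in Lemma~\ref{lem:smalldiff}, which is determined by $\Fcal_j$ and $Y_j$. If $V$ and $Y_j$ were independent given $\Fcal_j$, the last inequality would bound the conditional mean of $q_j\mathbf 1_{X_j}$ by $O(1/K+\sqrt{I_j/p})$. Their actual dependence adds at most $\sqrt{I_j}$. By Lemma~\ref{lem:indep}, the average of $\EE[q_j\mathbf 1_{X_j}]$ over all stages is therefore $O(1/K)$. Jensen's inequality and Lemma~\ref{lem:smalldiff} now give
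\begin{equation}
\label{eq:gain}
\sum_{\text{all stages}}\EE[-\log q_j]\ \ge\ \frac TL\,\bigl[(1-O(\delta_0))\log K-O(1)\bigr].
\end{equation}

It remains to add up these gains. By the spanner property, $\Fcal_{j+1}$ and $\Pi_{j+1}$ determine $y_s$ up to $O(1)$, for every active $s\le j$. They thus leave only $O(1)$ possibilities for $(\Pi_j,J_j)$, which implies
\[
H(\Fcal_{j+1},\Pi_{j+1})\ge H(\Fcal_j,\Pi_j)+H(Y_j\mid\Fcal_j,\Pi_j)+H(J_j\mid\Fcal_j,\Pi_j,Y_j)-O(1).
\]
Write $\iota=I(Y_j;V\mid\Fcal_j,\Pi_j)$. The second term on the right equals $H(Y_j\mid\Fcal_j,V)+\iota$. The third term is at least $\EE[-\log q_j]-\iota$, because $J_j$ is a function of $V$ once $\Fcal_j$ and $Y_j$ are fixed. Summing over the epoch, the final past, $\Fcal$, and the final vector, $\Pi$, satisfy
\[
H(\Fcal,\Pi)\ge H(\Sigma,\Theta)+\sum_jH(Y_j\mid\Fcal_j,V)+\sum_j\bigl(\EE[-\log q_j]-O(1)\bigr).
\]
On the other hand, $(\Fcal,\Pi)$ is determined by $\Sigma,\Theta,\Xi$, the box $Q$ at the end of the epoch, and the numbers of at most $D+1$ parts within their boxes. Hence,
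\[
H(\Fcal,\Pi)\le H(\Sigma,\Theta)+H(\Xi\mid\Sigma,\Theta)+H(Q\mid\Sigma,\Xi)+(D+1)AG .
\]
Compare the two bounds using \eqref{eq:Ylower}, sum over the epochs, and apply \eqref{eq:budget}, \eqref{eq:small}, and \eqref{eq:gain}. After dividing by $T$, we get
\[
(1-O(\delta_0))\,\kappa\,(1-4/m)-O(1/L)\le\kappa-\vartheta+\ee_0 .
\]
Since $4\kappa/m\le\vartheta/4$, this is false for small $\delta_0$ and large $g$.
\end{proof}

\section{Cuttings of a Band}
\label{sec:4}

We return to arrangements. In this section and the next, $d\in\{2,3\}$, and we assume $\alpha_{d-1}=0$ and $\alpha=\alpha_d>0$. Set $\gamma=\alpha/10$, let $\ee$ be small in terms of $\alpha$, and let $r$ be a large constant.

\subsection{Rising and Falling Hyperplanes}

Fix a generic direction $e$ in $\R^D$. Relative to a hyperplane $z$ of the arrangement, another hyperplane, $a$, is \emph{rising} if $a-z$ increases in direction $e$, and \emph{falling} otherwise. For $d=3$, a vertex on $z$ is \emph{mixed} if one of its other two planes is rising and one is falling.

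Let $\sigma$ be a simplex that comes with an upper bound $M$ on the number of hyperplanes that meet it. For $d=3$, we say that $z$ is \emph{mixed in $\sigma$} if it has at least $r^{-7}M^2$ mixed vertices in the interior of $\sigma$. For $d=2$, we say so if at least $r^{-7}M$ rising lines and at least as many falling lines cross $z$ in the interior of $\sigma$. We always assume that $M$ is large compared to $r$.

\begin{lemma}[Unmixed Hyperplanes]
\label{lem:unmixed}
If $z$ crosses $\sigma$ and is not mixed in it, then a band of width $O(M/r)$ contains $O(M^Dr^{-1+\ee})$ vertices on $z\cap\sigma$.
\end{lemma}

\begin{proof}
For $d=2$, the level along $z\cap\sigma$ is monotone except for $r^{-7}M$ steps, and the claim follows.

Let $d=3$. Suppose first that $N$ planes form no mixed vertex in the interior of the polygon $z\cap\sigma$. In each connected component of the union of their chords, all planes are rising or all are falling, and the other planes contribute a constant to the level. Within a component, we thus count vertices on one level of an arrangement of lines. Since $\alpha_2=0$, each level has $O(N^{1+\ee/3})$ vertices in the polygon.

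In general, discard the $O(M)$ vertices on the boundary of $\sigma$. Also discard the $O(M^2/r^3)$ vertices on planes that take part in more than $M/r^4$ mixed vertices. Pick each plane that meets $\sigma$ with probability $r^3/M$, and condition on picking the two planes of a remaining vertex of the band. With probability $1-O(1/r)$, the sample has no mixed vertex. By Chebyshev's inequality, with probability $1-O(1/r)$ the level of the vertex in the sample lies in a fixed range of $O(r^2)$ values. Taking expectations, the number of remaining vertices times $r^6/M^2$ is $O(r^2\cdot r^{3+\ee})$.
\end{proof}

Given a set $S$ of hyperplanes, consider the points of $z$ that lie on or above all members of some subset of $S$. If this set is non-empty and contained in the interior of $\sigma$, we call it an \emph{upper island} of $S$ in $z\cap\sigma$. \emph{Lower islands} are defined symmetrically.

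\begin{lemma}[Islands]
\label{lem:island}
Let $d=3$. If $N$ planes have no island in $z\cap\sigma$, then each level of their arrangement has $O(N)$ mixed vertices in the interior of $z\cap\sigma$.
\end{lemma}

\begin{proof}
Within the polygon, the edges of level $j$ form disjoint simple curves. Orient them so that the cells of level $j$ are on the left and those of level $j+1$ on the right. No curve is closed. Indeed, suppose a point $q$ just inside a closed curve has level $j+1$. The points of $z$ that lie above all planes below $q$ form a convex set in which the level is at least $j+1$. This set cannot cross the curve, so its closure is an island. The case in which $q$ has level $j$ is symmetric.

The curves are thus arcs that end on the boundary, and there are at most $N$ of them for all levels together. An arc of level $j$ turns left at vertices of level $j$ and right at vertices of level $j-1$. Its direction passes through $\pm e$ exactly at the mixed vertices. Closing the arc along the convex boundary shows that its total signed turning is $O(1)$. Hence, the numbers of mixed vertices of levels $j$ and $j-1$ differ by at most a constant times the number of arcs of level $j$. Now sum over $j$.
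\end{proof}

\subsection{One Step of the Cutting}

We start with a standard consequence of random sampling.

\begin{lemma}[Covering]
\label{lem:cover}
Let $X$ be a $q$-dimensional polytope with $O(1)$ facets that is met by at most $M$ hyperplanes, whose traces form a simple arrangement, and let $2\le s\le r$. If the band of width $2M/s$ contains at most $\nu M^q$ vertices of the traces in $X$, then the band of width $M/s$ within $X$ is covered by $\tO(\nu s^q+s^{q-1})$ simplices in $X$, each met by $O(M/s)$ hyperplanes.
\end{lemma}

\begin{proof}
Take a sample as in Proposition~\ref{prop:sample}, with parameter $2s$ and $m=O(\log s)$. The level varies by at most $M/s$ in each cell of the sample, so the cells that meet the narrower band lie in the wider one. The expected number of vertices of the sample in the wider band is $\tO(\nu s^q)$, and $\tO(s^{q-1})$ more lie on the boundary of $X$. Triangulate these cells, with a number of simplices linear in the number of their vertices.
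\end{proof}

We need a cutting in which every vertical hyperplane meets few simplices. Cells with many facets get in the way, so we set them aside. Each simplex will be \emph{ordinary} or \emph{exceptional}, and its \emph{weight}, $\omega$, is $r^{-3\gamma}$ or $r^{-3\gamma-4}$, respectively.

\begin{lemma}[One Step]
\label{lem:step}
Let $\sigma$ be a simplex met by at most $M$ hyperplanes. A band of width at most $M/r$ is covered within $\sigma$ by simplices in $\sigma$ with disjoint interiors, each of which meets the band and at most $M/r$ hyperplanes, such that:
\begin{itemize}
\item[\rm(a)] at most $r^{D+\alpha+\ee}$ are ordinary and at most $r^{D+\alpha+\ee-\alpha\gamma}$ are exceptional;
\item[\rm(b)] those that meet a given vertical hyperplane, or a given hyperplane of the arrangement that is not mixed in $\sigma$ and contains no facet of $\sigma$, have total weight at most $r^{D-1}$;
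\item[\rm(c)] those whose vertical projections have a given point in their interiors have total weight at most $1$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a sample with parameter $2r$ and $m=O(\log r)$. Keep its cells in $\sigma$ that meet the band, triangulate them, and discard the simplices that miss the band. A cell and its simplices are exceptional if the cell has more than $r^\gamma\log^2r$ facets. The kept cells lie in the band of width $2M/r$.

By Lemma~\ref{lem:cover} and the definition of $\alpha$, for every $s\le r/2$ this wider band is covered by $\tO(s^{D+\alpha+\ee/2})$ auxiliary simplices, each met by $\tO(r/s)$ hyperplanes of the sample. Taking $s=r/2$ bounds the total number of simplices. Now take $s=r^{1-\gamma}$. An auxiliary simplex is met by $O(r^\gamma\log r)$ hyperplanes of the sample, so it cannot contain an exceptional cell. By the Zone Theorem, applied to its facets, it contains $\tO(r^{\gamma D})$ vertices of exceptional cells. The total is $\tO(r^{D+\alpha-\alpha\gamma+\ee/2})$, including the $\tO(r^D)$ vertices on the boundary of $\sigma$. This proves (a).

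For (b), apply Lemma~\ref{lem:cover} with $s=r/2$ to the intersection of $\sigma$ with the given hyperplane. A vertical hyperplane can be replaced by two generic ones on either side of it, and then $\nu=O(r^{-1+\ee})$ because $\alpha_{d-1}=0$. For an unmixed hyperplane that crosses $\sigma$, the same bound is Lemma~\ref{lem:unmixed}. In both cases, the hyperplane meets $\tO(r^{D-1+\ee})$ kept cells. This is also true if it touches $\sigma$ only in a face of dimension less than $D$. It therefore meets at most $r^{D-1+2\gamma}$ ordinary simplices. The exceptional simplices have total weight less than $1/2$, and (b) follows.

For (c), we may take the point generic. The vertical line through it meets the wider band in a segment that is crossed by $O(M/r)$ hyperplanes. It thus meets $O(\log r)$ kept cells and at most $r^{2\gamma}$ ordinary simplices.
\end{proof}

Given $n$ hyperplanes and a band of width $w=nr^{-N}$, with $w$ large compared to $r$, start with a simplex that contains all vertices and apply the lemma recursively. This gives the \emph{cutting tree} of depth $N$, in which the nodes at depth $i$ come with the bound $M=nr^{-i}$. For a descendant $\sigma$ of $\tau$, let $\omega(\tau,\sigma)$ be the product of the weights along the path, excluding the weight of $\tau$. Properties (b) and (c) multiply along the tree.

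\subsection{Chains}

Write $z\prec z'$ if $z<z'$ on the vertical projection of a node $\tau$. A \emph{chain over $\tau$} is a set of hyperplanes that is totally ordered by this relation. We show that a chain can have islands in only few descendants of $\tau$.

Let $z_1\prec\dots\prec z_u$ be a chain. Define $z_s$ for all real $s$ by linear interpolation between consecutive members, and by vertical translation beyond the first and the last. Consider the vertical prism over $\tau$, truncated far above and far below. Each of its points, $(x,y)$, lies on exactly one $z_s$, and we order the points lexicographically by $(s,x)$.

If $q'$ precedes $q$, then so does every point of the segment $qq'$ other than $q$. Also, at least one endpoint of a segment precedes its midpoint. For a set $S$ of hyperplanes, let ${\rm opt}(S)$ be the first point of the prism that lies on or above all of them. By the two properties, it is an extreme point of the feasible region, and it does not change if we delete the hyperplanes that do not pass through it. A vertex is \emph{critical} if it is the optimum of its own $d$ hyperplanes.

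\begin{lemma}[Critical Vertices]
\label{lem:critical}
In a simple arrangement, at most $\binom{j+D}{D}$ critical vertices have exactly $j$ hyperplanes above them.
\end{lemma}

\begin{proof}
Put each hyperplane into $S$ with probability $1-y$. There is exactly one set $S_0$ such that $S_0$ consists of the members of $S$ through ${\rm opt}(S_0)$ and no member of $S$ is above that point. For a fixed $S_0$ that can occur, this has probability $(1-y)^{|S_0|}y^{n(S_0)}$, in which $|S_0|\le d$ and $n(S_0)$ counts the other hyperplanes through or above the point. Hence,
\[
\sum_{S_0}\frac{y^{n(S_0)}}{(1-y)^{d-|S_0|}}=\frac1{(1-y)^d}.
\]
All terms are power series with non-negative coefficients, and each of the vertices in question contributes $y^j$. Compare the coefficients of $y^j$.
\end{proof}

Fix $0<\theta<1/10$, and let $g$ be large. A hyperplane $z$ is \emph{wavy} in a node $\sigma$ if, for some $h\in[\theta g,2\theta g]$, it is mixed in at least $h\,r^{(D-1)h}$ of the descendants $h$ steps below $\sigma$.

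\begin{lemma}[Wavy Chains]
\label{lem:chain}
Let $\tau$ be a node at least $2g$ steps above the leaves, and fix a chain over $\tau$. Then $\sum_\sigma\omega(\tau,\sigma)\le r^{(D+23\theta)g}$, in which the sum is over the descendants $g$ steps below $\tau$ in which some member of the chain is wavy.
\end{lemma}

\begin{proof}
Let $M$ be the bound at the depth of $\sigma$. We keep only the at most $Mr^g$ hyperplanes that meet $\tau$, which shifts all levels in $\tau$ by a constant, and we shift $k$ accordingly. Let $m=r^{6\theta g}$, and let $S$ contain each hyperplane with probability $m/M$. Suppose $z$ is wavy in $\sigma$, and write $s=r^h$, so that $s^3\le m$.

We claim that $S$ has an island in $z\cap\sigma$ with probability $\Omega(s^{-2})$. For $d=2$, with probability close to $1$, a rising and a falling line of $S$ cross $z$ inside $\sigma$, and the segment between them is an island.

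For $d=3$, there are at least $r^{-7}hM^2/s$ mixed vertices on $z$ inside $\sigma$ whose levels are within $2M/s$ of $k$. Let $N_\sigma$ be the number of planes in $S$ that meet $\sigma$. If both planes of such a vertex are picked, then by Chebyshev's inequality its level among these $N_\sigma$ planes lies in a fixed range of $O(m/s)$ values with probability at least $1/2$. So the expected number of mixed vertices of $S$ in this range is at least $\frac12r^{-7}hm^2/s$. By Lemma~\ref{lem:island}, the samples without island contribute only $O(m^2/s)$. Since $h$ is large, the mean of $N_\sigma^2$ times the indicator of an island is at least $m^2/s$. The claim follows from Cauchy--Schwarz and $\EE N_\sigma^4=O(m^4)$.

By Proposition~\ref{prop:sample}, except with probability $e^{-\Omega(m)}$, whenever $M$ hyperplanes pass below one point and above another, one of them belongs to $S$. Assume this, and assume that $S$ has an upper island in $z\cap\sigma$. Let $q_0$ be a point of the island, and let $q$ be the optimum of the hyperplanes in $S$ that are not above $q_0$. Since $q_0$ is feasible and $z$ belongs to the chain, $q$ lies on or below $z$. The point of $z$ vertically above $q$ is feasible as well, so it lies in the island.

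It follows that $q$ projects into the interior of the projection of $\sigma$, and hence that $q$ is a critical vertex formed by $d$ hyperplanes of $S$. Its level is at most that of the point above it, and at least that of $q_0$ minus $M+d$. Therefore, it is within $4M$ of $k$.

By Lemma~\ref{lem:critical}, the expected number of such vertices is
\[
O\bigl((m/M)^d\cdot M\cdot(Mr^g)^D\bigr)=O(m^3r^{Dg}).
\]
By Lemma~\ref{lem:step}(c), each serves descendants of total weight at most $1$. Lower islands are handled by turning the picture upside down. Since $m^3s^2\le r^{22\theta g}$, the lemma follows.
\end{proof}

\section{Size of a Level}
\label{sec:5}

We now extract systems of arbitrarily large depth from the cutting trees. This contradicts Theorem~\ref{thm:depth}, first for $d=2$ and then for $d=3$, and thus proves Theorem~\ref{thm:main}.

\subsection{Choosing the Scales}

By the definition of $\alpha$, there are bands for which the number of vertices divided by $n^{D+\alpha-\ee}w^{1-\alpha+\ee}$ is arbitrarily large. This forces $n/w$ to be large. After widening the band by a bounded factor, we may assume that $w$ is large compared to $r$, that $n/w=r^N$, and that the ratio is still at least $1$.

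In the cutting tree, choose uniformly at random a pair consisting of a leaf, $\sigma_N$, and a hyperplane, $Z$, that meets it. Let $\sigma_0,\dots,\sigma_N$ be the path, and write $P$ for this distribution. Each pair accounts for at most $w^D$ vertices, so there are at least $nr^{(D-1+\alpha-\ee)N}$ pairs. A leaf belongs to at most $w$ of them. Hence,
\begin{equation}
\label{eq:entropies}
H(\sigma_N\mid Z)\ge(D-1+\alpha-\ee)N\log r,\qquad
H(\sigma_N)\ge(D+\alpha-\ee)N\log r .
\end{equation}
Define
\[
a_i=\log\frac{\omega(\sigma_i,\sigma_{i+1})}{r^{D-1}P(\sigma_{i+1}\mid\sigma_i)},
\qquad
b_i=\log\frac{\omega(\sigma_i,\sigma_{i+1})}{r^{D-1}P(\sigma_{i+1}\mid Z,\sigma_i)} .
\]
Given $\kappa$ and $\vartheta$, a segment $[t,t+g]$ is \emph{typical} if, on average over $t\le i<t+g$, we have $a_i>\kappa+\vartheta$, $b_i>\vartheta$, and $a_i-b_i<\kappa-2\vartheta$. Here $t$ need not be a multiple of $g$. Writing $\omega=\omega(\sigma_t,\sigma_{t+g})$, a typical segment satisfies
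\begin{align}
P(\sigma_{t+g}\mid\sigma_t)&\le\omega\,r^{-(D-1)g}e^{-(\kappa+\vartheta)g},\label{eq:typ1}\\
P(\sigma_{t+g}\mid Z,\sigma_t)&\le\omega\,r^{-(D-1)g}e^{-\vartheta g},\label{eq:typ2}\\
P(\sigma_{t+g}\mid Z,\sigma_t)&\le e^{(\kappa-2\vartheta)g}P(\sigma_{t+g}\mid\sigma_t).\label{eq:typ3}
\end{align}

\begin{lemma}[Typical Segments]
\label{lem:typical}
There are $\kappa>\log r$, $0<\vartheta<\kappa/2$, $c>0$, and a function $\zeta(g)\to0$ such that the following holds for every $\theta>0$ and all large $T$. Some cutting tree has a node at least $2T$ steps above the leaves such that, after conditioning on this node and making it the root, with probability at least $c$:
\begin{itemize}
\item[\rm(1)] every segment of $[0,2T]$ of length at least $\theta^2T$ is typical;
\item[\rm(2)] for every $g$, at most $\zeta(g)T/g$ intervals of length $g$ in $[0,T]$ are not typical.
\end{itemize}
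\end{lemma}

\begin{proof}
Let $u_i=-\log_rP(\sigma_{i+1}\mid\sigma_i)$ and $v_i=-\log_rP(\sigma_{i+1}\mid Z,\sigma_i)$, and let $\chi_i$ indicate that $\sigma_{i+1}$ is exceptional. Since a node has at most $r^4$ children, these variables have uniformly exponential tails. Shift the index by a uniformly random amount and let $N\to\infty$. Along a subsequence, we get a two-sided stationary sequence as the limit in distribution. By Birkhoff's theorem, its forward and backward averages converge almost surely to the same limits, $\bar u,\bar v,\bar\chi$.

By Lemma~\ref{lem:step}(a), the numbers $r^{-(D+\alpha+2\ee-\alpha\gamma\chi)}$ add up to at most $1$ over the children of a node. So over any segment, the sum of $u_i-(D+\alpha+2\ee-\alpha\gamma\chi_i)$ exceeds $y$ with probability at most $r^{-y}$. This carries over to the limit and gives
\[
\bar u\le D+\alpha+2\ee-\alpha\gamma\bar\chi
\]
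almost surely. In the same way, $\bar v\le4$. By \eqref{eq:entropies}, $\EE\bar u\ge D+\alpha-\ee$ and $\EE\bar v\ge D-1+\alpha-\ee$. Markov's inequality gives $\bar u\ge D+\alpha-\sqrt\ee$ and $\bar\chi\le\sqrt\ee/(\alpha\gamma)$ with probability at least $1-3\sqrt\ee$. It also gives $\bar v\ge D-1+\alpha/2$ with probability at least $\alpha/10$.

For small $\ee$, all three inequalities hold with positive probability. Since $3\gamma=0.3\alpha$, they imply $\bar a>\log r$ and $\bar b>0$. We can thus fix $\kappa$ and $\vartheta$ such that, on an event $X$ of positive probability, $\bar a$ and $\bar b$ satisfy the three strict inequalities that define typical segments. Almost surely on $X$, (1) holds for all large $T$.

Call a time $h$-\emph{good} if all segments of length at least $h$ that start or end at it are typical. Almost surely on $X$, every time is $h$-good for some $h$, and the asymptotic density of the $h$-good times tends to $1$ as $h\to\infty$. Hence, the supremum over $T$ of the fraction of times in $[0,T]$ that are not $h$-good tends to $0$. By Egorov's theorem, the convergence is uniform on a subset of $X$ of positive probability. An interval of length $g$ with a $(g/4)$-good time in its middle half is typical, so (2) holds on this subset for a suitable $\zeta$.

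For fixed $T$, conditions (1) and (2) define an open set in finitely many coordinates. So it has probability at least $c$ for some finite tree and some shift, and hence also after conditioning on some node at that depth.
\end{proof}

\subsection{Constructing a System}

Choose $0<\theta<1/10$ such that $46\,\theta\log r\le\vartheta$ and $\theta\kappa<\vartheta$. Take the conditioned tree of Lemma~\ref{lem:typical}, keep the name $P$ for its distribution, and let $E_1$ be the event described by (1) and (2). Let $C_i$ be the vertical projection of $\sigma_i$. It has at most four facets, and we set $\beta=r^4$. Declare an interval regular if it is typical and the conclusion of (S3) holds. Then (S3) is true by definition, and (S2) follows from \eqref{eq:typ2} and Lemma~\ref{lem:step}(b).

\smallskip\noindent
\emph{Most intervals are regular.}
Fix $\sigma_t$ and a function $\lambda$ as in (S3). Take a spanner, $\psi_0,\dots,\psi_D$, of the affine functions that satisfy $|\psi|\le\lambda$ on $C_t$. Consider the hyperplanes
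\[
\psi_s=\frac{j\,e^{-\kappa g}}{D+1}\,\lambda,\qquad |j|\le(D+1)e^{\kappa g}.
\]
If $C_{t+g}$ misses them, then each $\psi_s/\lambda$ has oscillation at most $e^{-\kappa g}/(D+1)$ on it, and the conclusion of (S3) holds for $\lambda$. For all $\lambda$ together, there are $O(g^2e^{\kappa g})$ such hyperplanes. By \eqref{eq:typ1} and Lemma~\ref{lem:step}(b), an interval is thus typical but irregular with probability $O(g^2e^{-\vartheta g})$. By Markov's inequality, the fraction of such intervals of length $g$ exceeds $e^{-\vartheta g/2}$ with probability $O(g^2e^{-\vartheta g/2})$. This is summable in $g$. After removing a set of probability at most $c/4$ from $E_1$ and enlarging $\zeta$, condition (S1) holds on $E_1$.

\smallskip\noindent
\emph{The hyperplane is wavy.}
From now on, let $g=\theta T$ and $t=T+g$. We first check that $Z$ is unlikely to contain a facet of $\sigma_i$, for $t\le i\le t+g$. On $E_1$, the segment $[i,2T]$ is typical, and so is $[0,i]$. We bound the probability of $Z$ given $\sigma_i$ directly. Given the leaf of the full tree, $Z$ is uniform among the hyperplanes that meet it, and we have
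\[
P(Z\mid\sigma_i)=P(Z\mid\sigma_{2T})\,\frac{P(\sigma_{2T}\mid\sigma_i)}{P(\sigma_{2T}\mid Z,\sigma_i)}
\le\frac{P(\sigma_{2T}\mid\sigma_i)}{P(\sigma_{2T}\mid Z,\sigma_i)} .
\]
Equivalently, for a fixed hyperplane $z$, the probability of $E_1$ and $Z=z$, given $\sigma_i$, is at most the sum of $P(\sigma_{2T}\mid\sigma_i)$ over the descendants that meet $z$ and satisfy \eqref{eq:typ1}. By the Zone Theorem, a hyperplane meets $\tO(r^D)$ children of any node, so these children have total weight at most $r^D$. Since $\kappa>\log r$, the sum is at most $e^{-\vartheta(2T-i)}$. A simplex has only $d+1$ facets, so we can remove from $E_1$, at a cost of $o(1)$, the outcomes in which $Z$ contains a facet of one of these $\sigma_i$.

By \eqref{eq:typ2} and Lemma~\ref{lem:step}(b), the probability that $E_1$ holds and $Z$ is mixed in none of the $\sigma_{t+h}$, for $\theta g\le h\le2\theta g$, is now at most $e^{-\vartheta\theta g}$. Suppose next that $Z$ is not wavy in $\sigma_t$. Then it is mixed in fewer than $hr^{(D-1)h}$ descendants at depth $t+h$. By \eqref{eq:typ2}, the probability that $E_1$ holds and the path visits one of them is at most $he^{-\vartheta h}$. After removing another set of probability $o(1)$, we may therefore assume that $Z$ is wavy in $\sigma_t$ on all of $E_1$, and that $P(E_1)\ge c/2$.

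\smallskip\noindent
\emph{Few functions suffice.}
Draw $n_0=\lfloor e^{(\kappa-\vartheta)T}\rfloor$ independent copies of $Z$. Let $P_0$ choose one of them uniformly, and then choose the path according to $P(\cdot\mid Z)$. This ensures (S5) and preserves (S2). For a node $\sigma$ at depth $t$, let $\nu(\sigma)=P_0(E_1,\sigma_t=\sigma)$. By \eqref{eq:typ3} and the choice of $\theta$, we have $P(\sigma_t\mid Z)\le n_0P(\sigma_t)$ on $E_1$. So the mean of $\nu(\sigma)^2$ over the draws is at most
\[
P(\sigma)^2+\frac1{n_0}\sum_zP(z)\,P(E_1,\sigma\mid z)^2\le2P(\sigma)^2 .
\]
The mean of $P_0(E_1)$ is $P(E_1)$. We can therefore fix the draws such that $P_0(E_1)\ge c/4$ and $\sum_\sigma\nu(\sigma)^2/P(\sigma)=O(1)$. By Cauchy--Schwarz, every set $X$ of nodes at depth $t$ satisfies
\begin{equation}
\label{eq:chisq}
\nu(X)=O\bigl(\sqrt{P(X)}\bigr).
\end{equation}

\smallskip\noindent
\emph{Clusters.}
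Consider the pairs $(Z,\sigma_T)$ that extend to an outcome in $E_1$. There are $e^{O(T)}$ of them under $P_0$. After discarding pairs of total probability $o(1)$, we can sort them into $O(T)$ classes within which the probabilities differ by a factor at most $2$. For each node $\tau$ at depth $T$ and each class, remove antichains of size $Q=\lceil e^{\vartheta g/4}\rceil$, with respect to the order $\prec$ over $\tau$, for as long as possible. These antichains are the clusters, and $E$ is their union. Two incomparable functions agree somewhere in $C_T$, and a function has probability at most $2/Q$ given its cluster. So (S4) holds, and (S1) holds because it depends only on $(Z,\sigma_T)$.

It remains to show that $E$ is not too small. By Dilworth's theorem \cite{Dil50}, the functions left over at $\tau$ are covered by $O(TQ)$ chains. Let $X$ be the set of nodes $\sigma_t$ of the outcomes in $E_1$ that extend a leftover pair. In each of these nodes, a member of one of the chains is wavy. Furthermore, \eqref{eq:typ1} and $\kappa>\log r$ give $P(\sigma_t\mid\tau)\le\omega(\tau,\sigma_t)\,r^{-Dg}e^{-\vartheta g}$. By Lemma~\ref{lem:chain},
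\[
P(X)\le O(TQ)\,r^{23\theta g}e^{-\vartheta g}=O\bigl(Te^{-\vartheta g/4}\bigr)=o(1).
\]
By \eqref{eq:chisq}, the leftover pairs account for only $o(1)$ of $P_0(E_1)$. Hence, $P_0(E)\ge c/5$.

After decreasing $c$, we have a system of depth $T$ for every large $T$, with constants that do not depend on $T$. This contradicts Theorem~\ref{thm:depth} and completes the proof of Theorem~\ref{thm:main}. \qed

\section{Number of Chambers}
\label{sec:6}

The remaining bounds follow by duality and inversion. For $n$ points in general position in $\R^3$, a \emph{$j$-facet} is an oriented plane through three of the points that has exactly $j$ points on its positive side. It is a \emph{halving plane} if $j=(n-3)/2$.

\begin{corollary}[$k$-Sets]
\label{cor:ksets}
For every $\ee>0$ and $k\ge1$, a set of $n$ points in $\R^3$ has $O(nk^{1+\ee})$ $k$-sets. If the points are in general position, then there are $O(nk^{1+\ee})$ $j$-facets for each $j\le k$, and $O(n^{2+\ee})$ halving planes.
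\end{corollary}

\begin{proof}
Duality maps halving planes to vertices of a single level, so their number is bounded by Theorem~\ref{thm:main}. By a result of Agarwal, Aronov, Chan, and Sharir \cite{AACS98}, see also \cite[Theorem~11.1.1]{Mat02}, a bound of $O(n^{d-a})$ on the number of halving hyperplanes in $\R^d$ implies a bound of $O(n^{\lfloor d/2\rfloor}(j+1)^{\lceil d/2\rceil-a})$ on the number of $j$-facets. We apply this with $d=3$ and $a=1-\ee$.

A small perturbation destroys no $k$-set. In general position, each $k$-set corresponds to a cell of the dual arrangement, which has a vertex that is dual to a $j$-facet with $k-3\le j\le k$. Each vertex belongs to eight cells, and the bound on $k$-sets follows.
\end{proof}

Recall that a set is \emph{Delone} if it has positive packing radius and finite covering radius.

\begin{theorem}[Zones and Tessellations]
\label{thm:zones}
Let $\ee>0$ and $k\ge1$.
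\begin{itemize}
\item[\rm(a)] For a Delone set in $\R^3$, the $k$-th Brillouin zone of every point has $O(k^{2+\ee})$ chambers. The constant depends only on $\ee$ and the ratio of the two radii.
\item[\rm(b)] For any $n$ points in $\R^3$, the $k$-th Brillouin zones have $O(n^2k^{1+\ee})$ chambers in total, and the order-$k$ Voronoi tessellation has $O(n^2k^{1+\ee})$ three-dimensional regions. In general position, the same bound holds for its vertices.
\end{itemize}
\end{theorem}

\begin{proof}
A chamber in the $k$-th zone of $a$ is determined by the $k-1$ points inside the sphere that passes through $a$ and is centered at an interior point of the chamber. As in \cite[Section~5.2]{EGGHSW}, the inversion at $a$ maps these points to a $(k-1)$-set. In a Delone set, the sphere has radius $O(k^{1/3})$, so only $O(k)$ points matter. Corollary~\ref{cor:ksets} now gives (a).

Summing over $a$ gives the first claim in (b), and the second follows because every region contains a chamber. In general position, a vertex of the order-$k$ Voronoi tessellation is the center of a sphere through four points with $j\in\{k-3,k-2,k-1\}$ points inside. The inversion at one of the four points maps this sphere to a $j$-facet.
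\end{proof}

The exponents in (b) cannot be lowered, as a standard example shows. Place $n/2$ points on each of the lines $(s,0,1)$ and $(0,s,-1)$, with $s\in\R$. Any two segments, one on each line, are cut out by a common ball. For $2\le k\le n/4$, this gives at least $(k-1)(n/2-k)^2=\Omega(n^2k)$ regions.

\section{Discussion}
\label{sec:7}

This paper determines the exponents for $k$-sets and for order-$k$ Voronoi tessellations in $\R^3$. Theorem~\ref{thm:zones}(a) answers the three-dimensional case of Question~1b in \cite{EGGHSW} up to the factor $k^\ee$, and it does so for every point of every Delone set. Several questions remain.
\begin{itemize}
\item[1] Does Theorem~\ref{thm:main} hold for $d\ge4$? The best published bounds are much weaker; see \cite{Rub24}. Section~\ref{sec:3} works in every dimension, but Lemmas~\ref{lem:unmixed} and \ref{lem:island} rely on the topology of the plane. What is missing is a near-optimal bound for a level in an arrangement of \emph{oriented} hyperplanes in $\R^{d-1}$ that has no islands.
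\item[2] How fast does the factor hidden in $n^\ee$ grow? By \cite{Tot01}, it is at least $e^{\Omega(\sqrt{\log n})}$ for halving planes. Our proof gives no explicit upper bound.
\item[3] The bound in Theorem~\ref{thm:zones}(b) treats each of the $n$ zones as a worst case. Is the true size of the order-$k$ Voronoi tessellation in $\R^3$ always $O(n^2k)$?
\end{itemize}

\end{document}
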